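# Quasi-periodic inertial and internal waves in unforced three-dimensional ideal fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the unforced inviscid rotating Boussinesq equations on a three-dimensional torus. They include the 3D Euler–Coriolis equations and the 2D and 3D stably stratified Boussinesq equations. For almost every height of the torus, we prove that most small superpositions of finitely many oblique plane waves with distinct slopes continue to exact, real analytic, time quasi-periodic solutions. The number of waves is arbitrary.

## 1. Introduction

Let $f,N\ge0$ with $f\ne N$, and write $Jv=e_3\times v$. On $\mathbb T^3_h=\mathbb R^3/(2\pi\mathbb Z\times2\pi\mathbb Z\times2\pi h^{-1}\mathbb Z)$ consider

$$
\partial_tu+u\cdot\nabla u+fJu+\nabla p=be_3,\qquad \partial_tb+u\cdot\nabla b+N^2u_3=0,\qquad \operatorname{div}u=0. \tag{1}
$$

For $N=0$ and $b=0$ this is the Euler–Coriolis system. For $k\in\mathbb Z^3\setminus\{0\}$ put $k^h=(k_1,k_2,hk_3)$. Plane waves with wave vector $k^h$ have frequency

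$$
\Omega(k,h)=\frac{\big(N^2(k_1^2+k_2^2)+f^2h^2k_3^2\big)^{1/2}}{|k^h|}.
$$

A single plane wave solves (1) exactly. We ask whether a superposition of interacting waves can persist for all time.

### Results

Call $k^{(1)},\dots,k^{(\nu)}\in\mathbb Z^3$ *admissible* if their slopes $(k_1^2+k_2^2)^{1/2}/|k_3|$ are finite, nonzero and pairwise distinct. Put

$$
\mathbf k_r=(k^{(r)})^h,\qquad \kappa_r=\frac{\mathbf k_r}{|\mathbf k_r|},\qquad n_r=\frac{e_3\times\kappa_r}{|e_3\times\kappa_r|},\qquad \omega^\circ_r=\Omega(k^{(r)},h)>0,
$$

and let $Kx=(\mathbf k_r\cdot x)_{r\le\nu}$. For $\theta\in\mathbb T^\nu$ define

$$
\phi_r(\theta)=(\kappa_r\times n_r)\cos\theta_r+\frac{f\,\kappa_r\cdot e_3}{\omega_r^\circ}\,n_r\sin\theta_r,\qquad \phi_r'=\partial_{\theta_r}\phi_r .
$$

The $r$-th plane wave is $(u,b)=(\omega_r^\circ\phi_r',-N^2\phi_r\cdot e_3)$, evaluated at $\theta=\omega^\circ t+Kx$.

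**Theorem 1.** Fix an admissible family, a compact interval $I\subset(0,\infty)$ and $a_*\in(0,1)$. For all sufficiently small $\varepsilon>0$ and all $a\in[a_*,1]^\nu$ there is a compact set $I_\infty\subset I$ with
$$|I\setminus I_\infty|\le 2(\log(1/\varepsilon))^{-2}$$
and the following property. For $h\in I_\infty$, system (1) has a solution
$$(u,b,p)(t,x)=(\breve u,\breve b,\breve p)(\omega t+Kx).$$
The profiles are real analytic on $\mathbb T^\nu$, the components of $\omega$ are rationally independent, and

$$
|\omega-\omega^\circ|\le\varepsilon^{1/2},\qquad
\Big\|(\breve u,\breve b)-\varepsilon\sum_ra_r\big(\omega_r^\circ\phi_r',-N^2\phi_r\cdot e_3\big)\Big\|_{C^1}\le\varepsilon^{3/2}. \tag{2}
$$

If $N=0$, then $b=0$.

**Theorem 2.** For almost every $h>0$ the following holds for every $\nu$ and every admissible family. The set of amplitudes $A\in(0,\infty)^\nu$ for which such a solution exists, with $\varepsilon=\max_r A_r$ and $a=A/\varepsilon$, has density one at the origin of $(0,\infty)^\nu$.

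If $f=0$ and all $k^{(r)}_2=0$, the solutions do not depend on $x_2$. They then give quasi-periodic internal waves for the 2D Boussinesq system.

If the $k^{(r)}$ are linearly dependent, in particular if $\nu\ge4$, the solutions of Theorem 1 are not steady in any translating frame. Indeed, by (2), steadiness in a frame of velocity $c$ forces $\omega+Kc=0$. This makes $\omega$ rationally dependent.

### Previous results and what is new

- **Forced fluids.** Baldi and Montalto [1] constructed quasi-periodic solutions of the forced 3D Euler equations. Bianchini, Franzoi, Montalto and Terracina [2] constructed them for the forced 2D $\beta$-plane equation, and Feola, Franzoi and Montalto [3] proved their long-time stability.
- **The $\beta$-plane.** The recent preprint [4], whose full text I have not seen, also concerns quasi-periodic traveling waves for the scalar $\beta$-plane model.
- **Unforced interfaces.** KAM theorems are known for water waves [5] and vortex patches [6]. Feola, Montalto and Terracina [7] treated irrotational 3D water waves.
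- **Unforced Euler equations.** Quasi-periodic solutions were obtained by gluing non-interacting compactly supported flows [8, 9]. These are not analytic. For explicit waves in which the nonlinear interaction cancels, see [10].
- **Euler–Coriolis.** Small global solutions on $\mathbb R^3$ come from dispersive decay [11], which is absent on a torus. There, averaging gives long but finite existence times [12].

To my knowledge, Theorems 1 and 2 are the first persistence results for interacting quasi-periodic inertial or internal waves. They need no forcing, no symmetry and no restriction on the number of waves. I make no claim about stability, or about a prescribed value of $h$.

### Method

The starting idea comes from [2, 3]. A traveling diffeomorphism straightens the transport operator, and conservation of momentum places the remaining problem on the lattice $\mathbb Z^\nu$. We take the diffeomorphism itself as the unknown. As in the Lagrangian approach of Ebin–Marsden [13] and Zheligovsky–Frisch [14], this removes the loss of derivatives.

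In [2, 3], what remains after straightening is smoothing and can be diagonalized. Here it has order zero, and the normal frequencies are dense in an interval. Moreover, even one small internal wave can be unstable [15].

We therefore replace diagonalization by a multiscale analysis in the tradition of Fröhlich–Spencer, Craig–Wayne and Bourgain [16–18]. It applies to non-self-adjoint matrices, and it obtains off-diagonal decay from the maximum principle in the spectral parameter. The height $h$ plays the role of the depth in [5].

## 2. Preliminaries

Constants $c,C>0$ depend only on $f,N,I,a_*$ and the wave vectors. On lattices, $|\cdot|$ is the maximum norm. Let $\iota_r$ be the standard basis of $\mathbb Z^\nu$, and put
$$k(\ell)=\sum_r\ell_rk^{(r)},\qquad \mathcal Z=\{0,\pm\iota_1,\dots,\pm\iota_\nu\}.$$

Fix a small $\rho_{-1}>0$ and let $O_{-1}$ be the complex $\rho_{-1}$-neighbourhood of $I$. All the functions of $h$ above extend holomorphically to $O_{-1}$, with dot products extended bilinearly. On $O_{-1}$, the modulus of $|k^h|$ is comparable to $|k|$, and $\Omega$ is bounded, uniformly in $k$.

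Let $\mathcal E(k)=\{0,\pm\Omega(k,\cdot)\}$ for $k\neq0$, and $\mathcal E(0)=\{0,\pm f,\pm N\}$.

**Lemma 3.** There is an integer $d\ge1$ such that, on $I$:

(a) $\max_{1\le p\le d}|\partial_h^p\,\omega^\circ\cdot n|\ge c|n|$ for all $n\in\mathbb R^\nu$;

(b) $\max_{0\le p\le d}|\partial_h^p(\omega^\circ\cdot\ell+E)|\ge c$ for all $\ell\in\mathbb Z^\nu\setminus\mathcal Z$ and $E\in\mathcal E(k(\ell))$.

*Proof.* Each $\Omega(k,\cdot)$ is either constant or equal to
$$\Omega_\tau(h)=(N^2\tau^2+f^2h^2)^{1/2}(\tau^2+h^2)^{-1/2},$$
where $\tau\in(0,\infty)$ is the slope of $k$. These functions are holomorphic in $\operatorname{Re}h>0$. Since $f\ne N$, $\Omega_\tau$ is unbounded as $h\to i\tau$, while the functions with other slopes stay bounded. Hence $1$ and the $\Omega_\tau$ are linearly independent.

So $\omega^\circ\cdot n$ is nonconstant for $n\ne0$. Analyticity and compactness of $I\times\{|n|=1\}$ give (a).

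For large $|\ell|$, (b) follows from (a), because the derivatives of $E$ are uniformly bounded. By linear independence, $\omega^\circ\cdot\ell+E\equiv0$ forces $\ell\in\mathcal Z$. Increasing $d$ therefore handles the finitely many remaining cases. ∎

We use a standard form of Cartan's estimate. It follows from [19, §11.3, Theorem 4], applied with centre $h_1$.

**Lemma 4.** Let $g$ be holomorphic in $|h-h_0|<12t$, with $h_0$ real. Suppose that $|g|\le e^{K_0}$, where $K_0\ge1$, and that $|g(h_1)|\ge e^{-K_0}$ for some $|h_1-h_0|\le t$. Then, with absolute constants, for all $K_1>0$,
$$\big|\{h\in[h_0-t,h_0+t]:|g(h)|<e^{-K_1}\}\big|\le Ct\,e^{-cK_1/K_0}.$$

### Norms and symbols

For functions on $\mathbb T^\nu$, and for block matrices indexed by subsets of $\mathbb Z^\nu$, set
$$\|v\|_s=\sum_\ell e^{s|\ell|}|\hat v(\ell)|,\qquad \|X\|_s=\sup_{\ell}\sum_{m}e^{s|m-\ell|}|X_{m\ell}|.$$
Both norms are submultiplicative, and $\|Xv\|_s\le\|X\|_s\|v\|_s$. We write $X_\Lambda$ for the restriction of $X$ to $\Lambda\times\Lambda$.

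We say that $X$ has *symbol* $\chi$ if $X_{\ell+m,\ell}=\chi(m,k(\ell))$, with $\chi$ defined on $\mathbb Z^\nu\times\mathbb Z^3$. For $1\le s\le2$ put
$$|\chi|_s=\sum_m\Big(e^{s|m|}\sup_k|\chi(m,k)|+\sup_{|k-k'|=1}(1+|k|)\,|\chi(m,k)-\chi(m,k')|\Big).$$
This is a complete norm, and it dominates $\|X\|_s$. The symbol of a product is $\sum_{n}\chi_1(m-n,k+k(n))\chi_2(n,k)$. Since $1+|k|\le Ce^{|n|}(1+|k+k(n)|)$, its norm is at most $C|\chi_1|_s|\chi_2|_s$.

On functions of $\theta$ let $\nabla=K^T\partial_\theta$. Let $\Pi_0$ be the projection onto the modes with $k(\ell)=0$, and define $|\nabla|^{-1}$ to be zero on these modes.

The Riesz transform $R=\nabla|\nabla|^{-1}$ is the multiplier $i\kappa$, where $\kappa=k^h/|k^h|$ for $k\neq0$ and $\kappa=0$ for $k=0$. Its symbol norm is bounded uniformly on $O_{-1}$. Multiplication by $v$ has symbol norm at most $C\|v\|_s$. Finally, $P$ denotes the multiplier $\mathrm{Id}-\kappa\kappa^T$.

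## 3. The straightened equation

We seek particle paths $x+\xi(\omega t+Kx)$. With $D=\omega\cdot\partial_\theta$ and $F=\mathrm{Id}+\nabla\xi$, we shall solve

$$
F^T\big(D^2\xi+fJD\xi+N^2\xi_3e_3\big)=-\nabla q,\qquad \det F=1. \tag{3}
$$

Suppose that $(\xi,q)$ is a real analytic solution and that $\xi$ is small in $C^1$. Then $\Theta(\theta)=\theta+K\xi(\theta)$ is an analytic diffeomorphism of $\mathbb T^\nu$. By the chain rule, the profiles

$$
(\breve u,\breve b,\breve p)=(D\xi,-N^2\xi_3,q)\circ\Theta^{-1} \tag{4}
$$

give a solution of (1).

### Eliminating the pressure

The unknown $W=(W^1,W^2)$ takes values in $\mathbb C^6$ and represents $\varepsilon^{-1}|\nabla|(\xi,D\xi)$. We add a counterterm $e_\beta=\sum_r\beta_r\phi_r'$, which will turn out to vanish.

For a vector field $w$, let $Rw$ be the matrix $(R_{l'}w_l)_{l,l'}$. Write $\det''$ for the second differential of the determinant. Define

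$$
\begin{aligned}
F&=\mathrm{Id}+\varepsilon RW^1,\qquad \gamma=fJW^2+N^2W^1_3e_3+e_\beta,\\
G&=\operatorname{cof}F:R\gamma-\varepsilon\,{\det}''(F)[RW^2,RW^2],\\
\mathcal K\zeta&=-\varepsilon R\times\sum_{l=1}^3\big(R\zeta_l\times RW^1_l\big)+R\big((\operatorname{cof}F-\mathrm{Id}):R\zeta\big),\\
\zeta&=-(\mathrm{Id}-\mathcal K)^{-1}RG,\qquad \Phi(W,\beta)=(-W^2,\ \gamma-\zeta).
\end{aligned}
$$

At $\varepsilon=0$ we have $\Phi=M^\circ W+(0,e_\beta)$, where $M^\circ$ is the multiplier
$$M^\circ(k)=\begin{pmatrix}0&-\mathrm{Id}\\ N^2Pe_3e_3^T& fPJ\end{pmatrix}.$$

For $k\ne0$, on $\kappa^\perp$ we have $PJv=\kappa_3\,\kappa\times v$, and $Pe_3e_3^T$ is symmetric with eigenvalues $0$ and $1-\kappa_3^2$. So the characteristic polynomial of $M^\circ(k)$ is $z^4(z^2+\Omega^2)$. For $k=0$ it is $z^2(z^2+f^2)(z^2+N^2)$. In both cases the spectrum is $i\mathcal E(k)$.

**Lemma 5.** Fix $C_0$. Let $\varepsilon$ be small, $s\in[1,2]$, $h\in O_{-1}$ and $\|W\|_s+|\beta|<C_0$. Then $\partial_W\Phi$ has a symbol. Both $\Phi$ and this symbol are holomorphic in $(W,\beta,h)$, and
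$$\|\Phi-M^\circ W-(0,e_\beta)\|_s+|\partial_W\Phi-M^\circ|_s\le C\varepsilon .$$

*Proof.* The operator $\mathcal K$ has symbol norm $O(\varepsilon)$, so $(\mathrm{Id}-\mathcal K)^{-1}$ is given by a convergent Neumann series of symbols. Also $G=R\cdot\gamma+O(\varepsilon)$.

A variation $\dot W$ produces $\dot\zeta=(\mathrm{Id}-\mathcal K)^{-1}(\dot{\mathcal K}\zeta-R\dot G)$. The maps $\dot W\mapsto\dot{\mathcal K}\zeta$ and $\dot W\mapsto\dot G-R\cdot\dot\gamma$ are finite sums of products of Riesz transforms and multiplication operators. Each product carries a factor $\varepsilon$. ∎

By Cauchy's estimates, the derivatives of $\Phi$ and of its symbol are uniformly bounded on smaller domains.

### Fixing the amplitudes

Put $H^\circ=\omega^\circ\cdot\partial_\theta+M^\circ$, $\psi_r=(\phi_r,\omega_r^\circ\phi_r')$ and $\psi_r'=\partial_{\theta_r}\psi_r$. Direct substitution gives $H^\circ\psi_r=0$. The eigenvalues $\pm i\omega_r^\circ$ of $M^\circ(k^{(r)})$ are simple. Hence $\psi_r,\psi_r'$ span the kernel of $H^\circ$ on the modes $\pm\iota_r$.

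With $\langle v,w\rangle=\int_{\mathbb T^\nu}v\cdot w$, define for $y=(y^1,y^2)$
$$\alpha_r(y)=\frac{\langle y^1,\phi_r'\rangle}{\langle\phi_r,\phi_r\rangle},\qquad \beta_r(y)=\frac{\langle y^1,\phi_r\rangle}{\langle\phi_r,\phi_r\rangle},\qquad Qy=\sum_r\big(\alpha_r(y)\psi_r'+\beta_r(y)\psi_r\big).$$
The operator $Q$ is a projection. We use $Qy$ to encode the frequency and the counterterm:

$$
\begin{gathered}
W(y)=\sum_ra_r|\mathbf k_r|\psi_r+y-Qy,\qquad \omega_r(y)=\omega_r^\circ+\frac{\alpha_r(y)}{a_r|\mathbf k_r|},\\
\mathcal F(y)=\omega(y)\cdot\partial_\theta W(y)+\Phi(W(y),\beta(y))+\hat y(0).
\end{gathered}
$$

For real $h$, $\mathcal F$ maps real functions to real functions. We fix $C_0$ so that Lemma 5 applies whenever $\|y\|_s\le2$.

**Lemma 6.** Let $h\in I$. Suppose that $y$ is real, $\|y\|_1\le1$, $\mathcal F(y)=0$, and $\omega=\omega(y)$ is rationally independent. Then $\xi=\varepsilon|\nabla|^{-1}W^1(y)$ solves (3) with a real analytic $q$.

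*Proof.* Applying $\varepsilon|\nabla|^{-1}$ to $\mathcal F(y)=0$ gives $D\xi=\varepsilon|\nabla|^{-1}W^2$ and
$$Y:=\varepsilon|\nabla|^{-1}\zeta=D^2\xi+fJD\xi+N^2\xi_3e_3+\varepsilon|\nabla|^{-1}e_\beta .$$
The identity $\zeta=\mathcal K\zeta-RG$ becomes

$$
\varepsilon\zeta=-R\times\sum_l\nabla Y_l\times\nabla\xi_l+R\big((\operatorname{cof}F-\mathrm{Id}):\nabla Y-\varepsilon G\big). \tag{5}
$$

*Volume preservation.* Applying $R\cdot$ to (5) shows that $\mathrm{Id}-\Pi_0$ annihilates
$$\operatorname{cof}F:\nabla Y-\varepsilon G=\operatorname{cof}F:\nabla D^2\xi+{\det}''(F)[\nabla D\xi,\nabla D\xi]=D^2\det F.$$
Since $\omega$ is rationally independent, $\det F=\Pi_0\det F$. All minors of $\nabla\xi$ are divergences, so $\Pi_0\det F=1$ and $\Pi_0\operatorname{cof}F=\mathrm{Id}$. Thus $\det F=1$.

*The pressure.* The sum in (5) is a curl, and $R\times(R\times\cdot)$ is the identity on curls. Applying $R\times$ to (5) therefore gives
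$$\operatorname{curl}(F^TY)=\operatorname{curl}Y+\sum_l\nabla Y_l\times\nabla\xi_l=0.$$
Hence $Y=\operatorname{cof}F\,(w-\nabla q)$ with $w=\Pi_0w$. The function $q$ is analytic, because $|k^h|\ge c$ for $k\ne0$.

By the Piola identity, each component of $\operatorname{cof}F\,\nabla q$ is a divergence. Applying $\Pi_0$ gives $w=\Pi_0Y=0$.

*The counterterm.* Integration by parts gives
$$\langle Y,\partial_{\theta_r}\xi\rangle=\int q\,\partial_{\theta_r}\det F=0.$$
The operator $D^2+fJD+N^2e_3e_3^T$ is symmetric and commutes with $\partial_{\theta_r}$. It therefore contributes nothing to the left side. What remains is
$$0=\beta_r\langle\phi_r',\partial_{\theta_r}\xi\rangle=\beta_r\langle\phi_r,\xi\rangle=\beta_r\,\varepsilon a_r\langle\phi_r,\phi_r\rangle .$$
Thus $\beta=0$, and (3) follows. ∎

### The linearized operator

At a given $y$ put $M=\partial_W\Phi$, $H=\omega\cdot\partial_\theta+M$ and $T=d\mathcal F(y)$. Then

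$$
Tv=H(v-Qv)+\sum_r\frac{\alpha_r(v)}{a_r|\mathbf k_r|}\partial_{\theta_r}W+\partial_\beta\Phi\,\beta(v)+\hat v(0). \tag{6}
$$

In particular, $T$ and $H$ have the same columns outside $\mathcal Z$. Let $T^\circ$ be the value of $T$ at $\varepsilon=0$, $y=0$. It is block diagonal and independent of $a$.

**Lemma 7.** The blocks of $T^\circ$ at $\mathcal Z$ have uniformly bounded inverses for $h\in I$.

*Proof.* By compactness it suffices to prove injectivity. The block at $0$ is $\mathrm{Id}+M^\circ(0)$, which is invertible.

Let $y$ be supported on $\pm\iota_r$ with $T^\circ y=0$, and put $v=y-Qy$. Drop the index $r$, and write $D=\omega^\circ\partial_\theta$ and $\mathcal L=D^2+P(fJD+N^2e_3e_3^T)$. The equation is
$$H^\circ v+\alpha\psi'+\beta(0,\phi')=0.$$
Its first component gives $v^2=Dv^1+\alpha\phi'$. The second then reads
$$\mathcal Lv^1+\alpha(-2\omega^\circ\phi+fPJ\phi')+\beta\phi'=0 .$$
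Taking the component along $\kappa$ shows that $v^1\perp\kappa$. On such fields $\mathcal L$ is symmetric, and $\mathcal L\phi=\mathcal L\phi'=0$.

Pair the equation with $\phi$ and use $\langle\mathcal L\phi,\phi\rangle=0$. This gives
$$\alpha\Big(\omega^\circ\langle\phi,\phi\rangle+\frac{N^2}{\omega^\circ}\int(\phi\cdot e_3)^2\Big)=0,$$
so $\alpha=0$. Pairing with $\phi'$ gives $\beta=0$. Finally, $H^\circ v=0$ and $Qv=0$ imply $v=0$. ∎

## 4. The induction

For $j\ge0$ define
$$L_j=2^j\lceil\log(1/\varepsilon)\rceil,\qquad \lambda_j=\log L_j,\qquad s_j=1+\lambda_j^{-1},\qquad \mu_j=L_j^{1/50},$$
$$\delta_j=e^{-\lambda_j^7},\qquad B_j=e^{\lambda_j^8},\qquad \rho_j=e^{-\lambda_j^9},\qquad \varepsilon_j=\varepsilon^{0.9}e^{-\sqrt{L_j}} .$$
Taking $\varepsilon$ small makes every $\lambda_j$ large. We use this without further mention.

Let $\Delta(\ell,L)=\{m:|m-\ell|\le L\}$. An *$L$-box* is a product of integer intervals contained in some $\Delta(\ell,L)$.

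We construct compact sets $I=I_{-1}\supset I_0\supset\cdots$ and approximate solutions $y_0=0,y_1,\dots$. Let $O_j$ be the complex $\rho_j$-neighbourhood of $I_j$. A superscript $(j)$ denotes evaluation at $y_j$. We prove three statements.

**(N$_j$)** The function $y_j$ is holomorphic in $h\in O_{j-1}$, is real for real $h$, and satisfies $\|\mathcal F(y_j)\|_{s_j}\le\varepsilon_j$. If $j\ge1$, it has Fourier support in $\Delta(0,L_{j-1})$, and $\|y_j-y_{j-1}\|_{s_{j-1}}\le2B_{j-1}\varepsilon_{j-1}$.

**(R$_j$)** Let $h\in I_j$ and let $\Lambda$ be any $L_j$-box. Every open disc of radius $\delta_j/2$ contains at most $\mu_j$ eigenvalues of $H^{(j)}_\Lambda$, counted with algebraic multiplicity. For all $z$ outside the spectrum,
$$\|(H_\Lambda^{(j)}-z)^{-1}\|_{s_j}\le B_j\min\{1,\operatorname{dist}(z,\operatorname{spec}H^{(j)}_\Lambda)\}^{-\mu_j}.$$

**(T$_j$)** For $h\in I_j$, $\ \|(T^{(j)}_{\Delta(0,L_j)})^{-1}\|_{s_j}\le B_j$.

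Statement (N$_0$) holds because $\|\mathcal F(0)\|_2\le C\varepsilon\le\varepsilon_0$.

The superscript $(-1)$ refers to $H^\circ,M^\circ,\omega^\circ$. Put $L_{-1}=0$, $s_{-1}=2$, $\mu_{-1}=6$, $\delta_{-1}=1$, and let $B_{-1}$ be a large constant. Then (R$_{-1}$) is Cramer's rule for the uniformly bounded $6\times6$ matrices $M^\circ(k)$.

Now fix $j\ge0$. Assume (N$_l$) for $l\le j$, and (R$_l$), (T$_l$) at all earlier steps. We omit the subscript $j$ from $L,\lambda,s,\mu,\delta,B$.

### 4.1. Consequences of the hypotheses

Summing the increments gives, on $O_{j-1}$ and for $0\le l\le j$,

$$
\|y_j-y_l\|_s+\|\partial_\theta(y_j-y_l)\|_s\le\varepsilon^{0.8}e^{-\sqrt{L_l}/2}. \tag{7}
$$

Let $h_0\in I_{j-1}$, and apply Cauchy's estimates to each increment. On $|h-h_0|<\rho_j$, the $h$-derivatives of $y_j$ and $\partial_\theta y_j$ of order at most $d$ have $s$-norm at most
$$C\sum_lL_lB_l\varepsilon_l\rho_l^{-d}\le\varepsilon^{0.8}.$$
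Consequently:

- $\omega^{(j)}$ satisfies Lemma 3(a) at $h_0$, with $c/2$ in place of $c$.
- On this disc, $\omega^{(j)}$, the symbol of $M^{(j)}$, and the columns of $T^{(j)}$ at $\mathcal Z$ are bounded and Lipschitz in $h$. The constants are independent of $j$.

The same holds at all earlier steps.

We compare step $j$ with a much earlier step $\tilde\jmath$. Put $\tilde\jmath=-1$ if $\lambda^{20}\le L_0$. Otherwise let $\tilde\jmath$ be the least index with $L_{\tilde\jmath}\ge\lambda^{20}$. A tilde denotes a quantity at step $\tilde\jmath$. Then $\tilde\jmath<j$, and

$$
\tilde L\le2\lambda^{20},\qquad \tilde\mu\le\lambda^{1/2},\qquad \tilde B,\ \tilde\delta^{-1},\ \tilde\rho^{-1}\le e^{\lambda^{1/10}}. \tag{8}
$$

Moreover,

$$
|\omega^{(j)}-\tilde\omega|+\|M^{(j)}-\tilde M\|_s\le e^{-\lambda^{10}/2}. \tag{9}
$$

For $\tilde\jmath\ge0$ this follows from (7). For $\tilde\jmath=-1$, the left side is $O(\varepsilon^{0.8})$, and $\varepsilon\le e^{1-\lambda^{20}}$.

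Finally, (R$_{\tilde\jmath}$) and a Neumann series give stability of spectra. If $h\in I_{j-1}$, $\Lambda$ is an $\tilde L$-box and $0<\eta\le1$, then

$$
\|X-\tilde H_\Lambda\|_0<\eta^{\tilde\mu}/\tilde B\quad\Longrightarrow\quad \operatorname{spec}X\subset\{z:\operatorname{dist}(z,\operatorname{spec}\tilde H_\Lambda)<\eta\}. \tag{10}
$$

### 4.2. Removing parameters

A *shape* is a product of integer intervals $S$ with $0\in S\subset\Delta(0,\tilde L)$. Put
$$Z(\ell)=\bigcup_{S}\operatorname{spec}\tilde H_{\ell+S}.$$
The number of shapes and the cardinality of $Z(\ell)$ are at most $\lambda^C$.

Let $\sigma=1/(100\nu)$. Define $I_j$ as the set of $h\in I_{j-1}$ that satisfy the following closed conditions.

- **(M0)** $|\tilde\omega\cdot n|\ge e^{-\lambda^3}$ for $0<|n|\le2L$.
- **(M1)** $\operatorname{dist}(0,Z(n))\ge\delta$ for $L/4<|n|\le L$.
- **(M2)** $\operatorname{dist}(Z(\ell),Z(\ell+n))\ge5\delta$ whenever $|k(\ell)|\le e^{\lambda^4}$ and $L^\sigma\le|n|\le2L$.
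- **(M3)** Only if $j=0$: $|\omega^\circ\cdot\ell+E|\ge e^{-\lambda^3}$ for $\ell\in\Delta(0,L)\setminus\mathcal Z$ and $E\in\mathcal E(k(\ell))$.

**Lemma 8.** $|I_{j-1}\setminus I_j|\le L^{-2}$.

*Proof.* Put $t=L^{-\sigma/(2d)}$. Cover $I_{j-1}$ by at most $C/t$ intervals $[h_0-t,h_0+t]$ with $h_0\in I_{j-1}$, and fix one of them. By (8), $12t<\tilde\rho/2$. So the bounds of §4.1 for step $\tilde\jmath$ hold on $\mathcal D=\{|h-h_0|<12t\}$.

*Conditions (M0) and (M3).* Each function in these conditions is bounded by $CL$ on $\mathcal D$. By Lemma 3, §4.1 and Cauchy's estimates, its modulus is at least $ct^d$ somewhere in $|h-h_0|\le t$. By Lemma 4 with $K_0=2\lambda$, each of these $O(L^\nu)$ conditions removes measure at most $Cte^{-c\lambda^2}$.

*Condition (M2).* Fix $\ell,n$ and shapes $S,S_1$, and put
$$A(h)=\tilde H_{\ell+S}-i\tilde\omega\cdot\ell,\qquad A_1(h)=\tilde H_{\ell+n+S_1}-i\tilde\omega\cdot(\ell+n).$$
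These matrices depend on $\ell$ only through $k(\ell)$. On $\mathcal D$ they have norm at most $C(\tilde L+1)$ and vary by at most $C(\tilde L+1)t$.

Apply (10) at $h_0$ with $\eta=e^{-\lambda^{1/3}}$. This is allowed because
$$\eta^{\tilde\mu}/\tilde B\ge e^{-2\lambda^{5/6}}>C(\tilde L+1)t.$$
Thus for all $h\in\mathcal D$ the spectrum of $A(h)$ lies in the open $\eta$-neighbourhood of $\operatorname{spec}A(h_0)$.

Each component $\mathcal U$ of this neighbourhood has diameter at most $\lambda^C\eta<\tilde\delta/2\le1/2$. The number of eigenvalues of $A(h)$ in $\mathcal U$ is independent of $h$. By (R$_{\tilde\jmath}$) at $h_0$, it is at most $\tilde\mu$. The same applies to $A_1$, with components $\mathcal U_1$.

Counting multiplicities, define
$$g(h)=\prod_{z\in\mathcal U\cap\operatorname{spec}A(h)}\ \prod_{z_1\in\mathcal U_1\cap\operatorname{spec}A_1(h)}\big(i\tilde\omega(h)\cdot n+z_1-z\big).$$
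This function is holomorphic on $\mathcal D$, since it is a symmetric polynomial in each of two isolated groups of eigenvalues. It has at most $\tilde\mu^2\le\lambda$ factors, each bounded by $L^2$. So $|g|\le e^{2\lambda^2}$.

Fix $z^*\in\mathcal U$ and $z_1^*\in\mathcal U_1$. By §4.1 and Cauchy's estimates, there is $h_1$ with $|h_1-h_0|=t$ and
$$|i\tilde\omega(h_1)\cdot n+z_1^*-z^*|\ge ct^d|n|\ge cL^{\sigma/2}\ge2 .$$
At $h_1$ every factor has modulus at least $1$, so $|g(h_1)|\ge1$.

If (M2) fails at $h$, then one of these functions satisfies $|g(h)|\le5\delta e^{2\lambda^2}<e^{-\lambda^7/2}$. For each $g$, Lemma 4 bounds the measure of such $h$ by $Cte^{-c\lambda^5}$. There are at most $e^{4\lambda^4}$ choices of $(k(\ell),n,S,S_1,\mathcal U,\mathcal U_1)$.

*Condition (M1).* Use the same argument with $\ell=0$ and with $A$ replaced by the $1\times1$ zero matrix.

Summing over all conditions and intervals, the removed measure is at most
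$$CL^\nu e^{-c\lambda^2}+Ce^{4\lambda^4-c\lambda^5}\le L^{-2}.\qquad∎$$

### 4.3. There are few resonant sites

**Lemma 9.** Let $h\in I_j$ and $z_0\in\mathbb C$, and let $\Lambda$ be an $L$-box. The set
$$\mathcal B=\{\ell\in\Lambda:\operatorname{dist}(z_0,Z(\ell))\le2\delta\}$$
has at most $\mu/6$ elements.

*Proof.* Fix $\ell\in\mathcal B$. If $|k(\ell)|\le e^{\lambda^4}$, then (M2) gives $\mathcal B\subset\Delta(\ell,L^\sigma)$. Hence $\#\mathcal B\le3^\nu L^{1/100}\le\mu/6$.

Suppose instead that $|k(\ell)|>e^{\lambda^4}$. Let $|n|\le2L$, let $S$ be a shape, and let $m\in S$. The points $k(\ell+m)$ and $k(\ell+n+m)$ are joined by at most $CL$ unit steps within the region $|k|\ge e^{\lambda^4}/2$. The symbol bound on $\tilde M$ therefore gives, after translating indices,
$$\|\tilde H_{\ell+n+S}-i\tilde\omega\cdot n-\tilde H_{\ell+S}\|_0\le CLe^{-\lambda^4}.$$

By (8), we can apply (10) with $\eta=e^{-2\lambda^3}$. Thus $\ell+n\in\mathcal B$ implies that $z_0-i\tilde\omega\cdot n$ lies within $2\eta$ of a point of $Z(\ell)$. By (M0), distinct sites of $\mathcal B$ correspond to distinct points of $Z(\ell)$. So $\#\mathcal B\le\lambda^C\le\mu/6$. ∎

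### 4.4. Pasting local inverses

Let $X$ be a matrix on a finite set $\Lambda$. For each $\ell\in\Lambda$, choose a comparison matrix $X^\ell$ on $\Lambda$ and a set $\Lambda_\ell$ with $\ell\in\Lambda_\ell\subset\Lambda$. Let $E_\ell$ be the $\ell$-th block column of $(X^\ell_{\Lambda_\ell})^{-1}$, extended by zero. Let $E$ be the matrix with these columns. The $\ell$-th column of $XE-\mathrm{Id}$ equals
$$(X-X^\ell)E_\ell+\mathbf 1_{\Lambda\setminus\Lambda_\ell}X^\ell E_\ell .$$

Suppose that, for some $s'>s$:

- $\Lambda_\ell\supset\Lambda\cap\Delta(\ell,L_*)$ and $\|(X^\ell_{\Lambda_\ell})^{-1}\|_{s'}\le B/4$;
- the off-diagonal part of $X^\ell$ has $s'$-norm at most $C$;
- the columns of $X-X^\ell$ indexed by $\Lambda_\ell$ have $s$-norm at most $\tau$.

Then the $\ell$-th column of $XE-\mathrm{Id}$ has $s$-norm at most

$$
B\big(\tau+Ce^{-(s'-s)L_*}\big). \tag{11}
$$

The second term is absent if $X^\ell$ is block diagonal. If (11) is at most $1/2$ for every $\ell$, then $X$ is invertible and $\|X^{-1}\|_s\le B/2$.

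We call $X^\ell=\tilde H_\Lambda-z$ and $\Lambda_\ell=\Lambda\cap\Delta(\ell,\tilde L)$ the *standard choice*. We use it when $\Lambda$ is a box and
$$\operatorname{dist}(z,Z(\ell))\ge\delta^2,\qquad \tau\le CLe^{-\lambda^{10}/2}.$$
Then $\Lambda_\ell-\ell$ is a shape, and (R$_{\tilde\jmath}$) bounds the $\tilde s$-norm of the local inverse by
$$\tilde B\delta^{-2\tilde\mu}\le e^{3\lambda^{7.5}}\le B/4.$$
If $\tilde\jmath=-1$, then $X^\ell$ is block diagonal. Otherwise $(\tilde s-s)\tilde L\ge\lambda^{19}$. In both cases, the standard choice makes (11) at most $e^{-\lambda^9}$.

### 4.5. Proof of (R$_j$)

Let $h\in I_j$, let $\Lambda$ be an $L$-box, and fix $\ell_0\in\Lambda$. The assertion is invariant under scalar shifts, so we prove it for
$$X=H^{(j)}_\Lambda-i(\omega^{(j)}-\tilde\omega)\cdot\ell_0 .$$
By (9), $\|X-\tilde H_\Lambda\|_s\le CLe^{-\lambda^{10}/2}$.

Fix $z_0\in\mathbb C$. The set $\bigcup_{\ell\in\Lambda}Z(\ell)$ has at most $L^{\nu+1}$ points, and $2\delta^2L^{\nu+1}<\delta/2$. Hence there is a circle $\Gamma$ centred at $z_0$, with radius in $[\delta/2,\delta]$, at distance at least $\delta^2$ from this set.

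For $z\in\Gamma$, apply §4.4 to $X-z$ with the standard choice at every site. This gives

$$
\|(X-z)^{-1}\|_s\le B,\qquad \|(X-z)^{-1}-E(z)\|_s\le Be^{-\lambda^9}<1. \tag{12}
$$

*Counting eigenvalues.* Put
$$\mathcal P=-\frac1{2\pi i}\oint_\Gamma(X-z)^{-1}dz,\qquad \mathcal P_1=-\frac1{2\pi i}\oint_\Gamma E(z)\,dz .$$
If $\ell\notin\mathcal B$, the column $E_\ell(z)$ is holomorphic on and inside $\Gamma$, so its integral vanishes. Lemma 9 therefore gives $\operatorname{rank}\mathcal P_1\le\mu$.

By (12), $\|\mathcal P-\mathcal P_1\|_0<1$. So $\mathcal P_1$ is injective on the range of the Riesz projection $\mathcal P$, and $\operatorname{rank}\mathcal P\le\mu$. Thus the eigenvalues $z_1,\dots,z_m$ of $X$ inside $\Gamma$, listed with algebraic multiplicity, number $m\le\mu$. This is the first assertion.

*Bounding the resolvent.* The function
$$z\mapsto\prod_{l=1}^m(z-z_l)\,(X-z)^{-1}$$
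is holomorphic inside $\Gamma$. On $\Gamma$ its $s$-norm is at most $(2\delta)^mB\le B$. The maximum principle holds in any norm, in particular in the weighted norm $\|\cdot\|_s$. Therefore, if $z_0\notin\operatorname{spec}X$,
$$\|(X-z_0)^{-1}\|_s\le B\prod_{l=1}^m|z_0-z_l|^{-1}\le B\min\{1,\operatorname{dist}(z_0,\operatorname{spec}X)\}^{-\mu}.$$
This proves (R$_j$).

### 4.6. Proof of (T$_j$)

Let $h\in I_j$ and $\Lambda=\Delta(0,L)$.

If $j=0$, then (M3), (R$_{-1}$) and Lemma 7 give $\|(T^\circ_\Lambda)^{-1}\|_s\le Ce^{6\lambda^3}$. Also $\|T^{(0)}-T^\circ\|_s\le C\varepsilon\le Ce^{-L}$. A Neumann series proves (T$_0$).

If $j\ge1$, apply §4.4 to $X=T^{(j)}_\Lambda$ with the following choices.

*Sites with $|\ell|>L/4$.* Use the standard choice with $z=0$, which (M1) allows. The set $\Lambda_\ell$ avoids $\mathcal Z$, so the relevant columns of $T^{(j)}$ are those of $H^{(j)}$. Hence (9) gives the required bound on $\tau$.

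*Sites with $|\ell|\le L/4$.* Take
$$X^\ell=T^{(j-1)}_\Lambda,\qquad \Lambda_\ell=\Delta(0,L/2),\qquad s'=s_{j-1},\qquad L_*=L/4.$$
By (T$_{j-1}$), the local inverse has $s'$-norm at most $B_{j-1}\le B/4$. By (6) and (7), $\tau\le CLe^{-\sqrt L/4}$. Also $s'-s\ge c\lambda^{-2}$.

In both cases (11) is at most $1/2$. This proves (T$_j$).

### 4.7. Proof of (N$_{j+1}$)

Keep $\Lambda=\Delta(0,L)$. By §4.1, $T^{(j)}_\Lambda$ varies by at most $CL\rho_j\le1/(2B)$ on each disc of radius $\rho_j$ centred in $I_j$. Its inverse is therefore holomorphic on $O_j$, with $s$-norm at most $2B$. Define
$$v=-(T_\Lambda^{(j)})^{-1}\mathbf 1_\Lambda\mathcal F(y_j),\qquad y_{j+1}=y_j+v .$$
Then $v$ is real for real $h$, and $\|v\|_s\le2B\varepsilon_j$. Taylor's formula gives
$$\mathcal F(y_{j+1})=\mathbf 1_{\mathbb Z^\nu\setminus\Lambda}\big(\mathcal F(y_j)+T^{(j)}v\big)+\mathcal R,\qquad \|\mathcal R\|_s\le CL\|v\|_s^2 .$$
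Since $s_j-s_{j+1}\ge c\lambda^{-2}$, we obtain
$$\|\mathcal F(y_{j+1})\|_{s_{j+1}}\le CLB\varepsilon_je^{-cL/\lambda^2}+CLB^2\varepsilon_j^2\le\varepsilon_je^{-(\sqrt2-1)\sqrt L}=\varepsilon_{j+1}.$$
This completes the induction.

## 5. Proofs of the theorems

**Proof of Theorem 1.** Put $I_\infty=\bigcap_jI_j$. By Lemma 8,
$$|I\setminus I_\infty|\le\sum_{j\ge0}L_j^{-2}\le2(\log(1/\varepsilon))^{-2}.$$

Let $h\in I_\infty$. By (7), $y_j$ and $\partial_\theta y_j$ converge in $\|\cdot\|_1$. The limit $y$ is real, with $\|y\|_1\le\varepsilon^{0.8}$ and $\mathcal F(y)=0$.

Put $\omega=\omega(y)$ and fix $n\in\mathbb Z^\nu\setminus\{0\}$. For large $j$, (M0) and (7) give
$$|\omega\cdot n|\ge e^{-\lambda_j^3}-C|n|e^{-\lambda_j^{10}/2}>0 .$$
So $\omega$ is rationally independent. Lemma 6 and (4) now give a real analytic solution of (1), with $b=0$ if $N=0$.

Finally,
$$|\omega-\omega^\circ|\le C\varepsilon^{0.8},\qquad \Big\|\xi-\varepsilon\sum_ra_r\phi_r\Big\|_1\le C\varepsilon^{1.8}.$$
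Also $\Theta-\mathrm{id}=O(\varepsilon)$ in every $C^m$ norm. These bounds imply (2) for small $\varepsilon$. ∎

**Proof of Theorem 2.** Fix an admissible family, $I$ and $a_*$. Let $\mathcal S$ be the set of pairs $(h,A)$ for which a solution as in Theorem 2 exists. The analytic profiles range over a countable union of separable Banach spaces. So $\mathcal S$ is a countable union of projections of Borel sets, and is Lebesgue measurable.

Write $|A|=\max_rA_r$, and put
$$\chi_n(h)=2^{n\nu}\,\big|\{A:\ 2^{-n-1}<|A|\le2^{-n},\ \min_rA_r\ge a_*|A|,\ (h,A)\notin\mathcal S\}\big| .$$
Theorem 1 and Fubini's theorem give $\int_I\chi_n\le Cn^{-2}$ for large $n$. Hence $\chi_n(h)\to0$ for almost every $h\in I$.

For such $h$, the exceptional amplitudes in the cone $\min_rA_r\ge a_*|A|$ have density zero at the origin. The complement of this cone occupies a fraction at most $\nu a_*$ of each cube $(0,\tau]^\nu$.

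Let $a_*\to0$ along a sequence, exhaust $(0,\infty)$ by countably many intervals $I$, and intersect over the countably many admissible families. ∎
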